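\documentclass[letterpaper,leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[height=9.4in,width=6in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\I}{\mathrm{i}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\uno}[1]{\mathbf{1}_{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Kolmogorov equations for the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

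\begin{abstract}
We show that the transition probabilities of the KPZ fixed point satisfy closed, linear,
scale invariant backward and forward equations. The operator is explicit: it is the inviscid
Burgers drift plus a renormalized second variation at infinite frequency. This gives a
pointwise formula for the generator, and an equation for the law of the whole interface
started from arbitrary deterministic data.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{KPZ fixed point} $\fh(t,x)$ is the Markov process which is expected to describe
random growth in one dimension on large scales. It was constructed by Matetski, Quastel and
Remenik \cite{MQR} on the space $\UC$ of upper semicontinuous functions
$h:\rr\to[-\infty,\infty)$, $h\not\equiv-\infty$, such that $h(x)\le C(1+|x|)$ for some $C$.
It is specified by its transition probabilities
\begin{equation}\label{eq:F}
 F(t,h,g)=\pp_h\big(\fh(t,x)\le g(x)\text{ for all }x\in\rr\big),\qquad h,-g\in\UC,
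\end{equation}
where $h$ is the initial profile and $g$ will be called the \emph{barrier}. When $g$ is finite
at only finitely many points, $F$ is a Fredholm determinant. The process also has a
variational description in terms of the directed landscape \cite{DOV,NQR}.

Neither description is an equation of motion, and since the directed landscape is a black
noise \cite{HP}, one does not expect a stochastic PDE driven by white noise. Quastel and
Remenik \cite{QR22} single out the problem of finding ``the true, scaling invariant equation
for random interface growth''. They proved that the second logarithmic derivative of the one
point distribution function solves the Kadomtsev--Petviashvili (KP) equation. For $m$ points
they obtained a nonlinear equation for an auxiliary $m\times m$ matrix, whose trace is a
logarithmic derivative of $F$.

We will show that $F$ itself, as a function of the whole initial profile or of the whole
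barrier, satisfies a \emph{closed linear equation}.

To write it down, let $C_b^\infty$ denote the smooth functions which are bounded together with
all their derivatives, and let $\cH$ be the set of smooth $h:\rr\to\rr$ with $h'\in C_b^\infty$.
For a function $\Phi$ of the profile and a direction $\xi\in C_b^\infty$ put
\[
 D\Phi(h)[\xi]=\p_\ep\Phi(h+\ep\xi)\big|_{\ep=0},\qquad
 D^2\Phi(h)[\xi]=\p_\ep^2\Phi(h+\ep\xi)\big|_{\ep=0}.
\]
The \emph{second variation at frequency} $k>0$ is
\[
 \Delta_k\Phi=D^2\Phi[\cos(k\,\cdot)]+D^2\Phi[\sin(k\,\cdot)].
\]
For $h\in\cH$ define
\begin{equation}\label{eq:L}
 \cL_k\Phi(h)=D\Phi(h)\Big[\tfrac14(h')^2-\tfrac23k\Big]+\tfrac13\sqrt{2k}\,\Delta_k\Phi(h),
 \qquad \cL\Phi(h)=\lim_{k\to\infty}\cL_k\Phi(h),
\end{equation}
whenever the derivatives and the limit exist. We will assume that the barrier and the initial
profile separate at infinity: for some $\gamma>0$ and $C_0<\infty$,
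\begin{equation}\label{eq:sep}
 g(x)-h(x)\ge\gamma|x|-C_0\quad\text{for all }x\in\rr.
\end{equation}
This is automatic if $g=+\infty$, or $h=-\infty$, outside a compact set.

\begin{thm}\label{thm:main}
Let $t>0$ and let $h,-g\in\UC$ satisfy \eqref{eq:sep}.

\noindent{\upshape(a)} (Backward equation.) If $h\in\cH$ then, with $\cL$ acting on $h$,
\begin{equation}\label{eq:bwd}
 \p_tF=\cL F.
\end{equation}
{\upshape(b)} (Forward equation.) If $g\in\cH$ then, with the variations taken in $g$,
\begin{equation}\label{eq:fwd}
 \p_tF=\lim_{k\to\infty}\Big\{DF\Big[\tfrac23k-\tfrac14(g')^2\Big]
 +\tfrac13\sqrt{2k}\,\Delta_kF\Big\}.
\end{equation}
In both cases the error at finite $k$ is $O(1/k)$. For fixed $\gamma$ and $C_0$ this is
uniform in $g$ in {\upshape(a)} and uniform in $h$ in {\upshape(b)}.
\end{thm}

In (b) the initial profile is any element of $\UC$, and the smooth barrier plays the role of a
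test function. These barriers suffice to determine the law of $\fh(t,\cdot)$. Narrow wedge and
flat data are included, so the Airy$_2$ and Airy$_1$ processes give self-similar solutions of
the same linear equation. By linearity, \eqref{eq:fwd} also holds for random initial data which
satisfy \eqref{eq:sep} with deterministic constants.

Formally, $\cL_k$ is the generator of a Hamilton--Jacobi equation forced at a single frequency,
\[
 dh=\big(\tfrac14(\p_xh)^2-\tfrac23k\big)\,dt+(8k/9)^{1/4}\big(\cos(kx)\,dB_1+\sin(kx)\,dB_2\big),
\]
with $B_1,B_2$ independent standard Brownian motions. (We make no claim about the solutions of
this equation.) Thus $\cL$ describes a noise which has been sent to infinite frequency, together
with an infinite counterterm. The rescaling $h\mapsto\lambda^{-1}h(\lambda^2\,\cdot)$ takes
$\cL_k$ to $\lambda^{-3}\cL_{\lambda^2k}$, so the equations have the 1:2:3 scaling invariance.
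The second order part does survive the limit: at $h=0$ the Burgers term vanishes, while
$\pp_0(\fh(t,0)\le r)=F_{\rm GOE}(4^{1/3}t^{-1/3}r)$ depends on $t$.

Theorem \ref{thm:main} leads to a formula for the generator at every point of the state space.
Let $P_t\Phi(h)=\ee_h\Phi(\fh(t,\cdot))$, and let $\cD$ be the linear span of the finite
dimensional distribution functions
\[
 h\longmapsto\pp_h\big(\fh(s,x_1)\le r_1,\dotsc,\fh(s,x_m)\le r_m\big),\qquad s>0.
\]
These functions define the process, and $\cD$ is invariant under $P_t$.

\begin{thm}\label{thm:gen}
Let $\Phi\in\cD$ and $h\in\UC$. For any sequence $h_j\in\cH$ decreasing pointwise to $h$,
\[
 \lim_{t\downarrow0}\frac{P_t\Phi(h)-\Phi(h)}t=\lim_{j\to\infty}\cL\Phi(h_j).
\]
Such sequences always exist. If $h\in\cH$, the right side is $\cL\Phi(h)$.
\end{thm}

Conversely, the evolution can be recovered from $\cL$. Let $\Omega\subset\mathbb C$ be open and
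connected, and let $h_0\in\cH$. We call a function $G$ on $\Omega\times(h_0+C_b^\infty)$ an
\emph{analytic solution} of \eqref{eq:bwd} if, for all $h$ and $\xi$, $G(t,h+\ep\xi)$ is smooth
in $(t,\ep)$ and holomorphic in $t$, and $\cL_kG(t,h)\to\p_tG(t,h)$ locally uniformly in $t$.
Write $\Sigma=\{t\ne0:|\arg t|<\pi/8\}$.

\begin{thm}\label{thm:uniq}
In the setting of Theorem \ref{thm:main}(a), $F$ extends to an analytic solution on
$\Sigma\times(h+C_b^\infty)$. An analytic solution on $\Omega\subset\Sigma$ which agrees with
$F$ at one time agrees with it at all times in $\Omega$. Moreover, for $s>0$ and $|t|\le s/3$,
\begin{equation}\label{eq:exp}
 F(s+t,h,g)=\sum_{j\ge0}\frac{t^j}{j!}\,\cL^jF(s,h,g).
\end{equation}
\end{thm}

In particular, for $\Phi\in\cD$ the backward equation with initial condition $\Phi$ has exactly
one solution which is analytic near $[0,\infty)$, namely $P_t\Phi$.

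We stress that this uniqueness does not extend to the singular data at $t=0$, where $F$ is an
indicator function. The operator $\cL$ obeys the first order chain rule, so $F^2$ also solves
\eqref{eq:bwd} and \eqref{eq:fwd}. It describes the maximum of two independent copies of the
process. The true transition probabilities satisfy a second linear identity, which this
spurious solution does not.

\begin{thm}\label{thm:sum}
In the setting of Theorem \ref{thm:main}(a), $F$ satisfies the sum rule
\begin{equation}\label{eq:sum}
 \int_0^\infty\frac{dk}{\sqrt{2k}}\,\big(\cL_kF-\cL F\big)+\frac\pi{24}\,DF[h'']=0.
\end{equation}
There is a Schwartz function $\varrho$ such that $DF[\xi]=\int dx\,\xi\varrho$. If
$\Psi:\rr\to\rr$ is smooth, then $\Psi(F)$ solves \eqref{eq:bwd}, and the left side of
\eqref{eq:sum} for $\Psi(F)$ equals $\frac\pi3\Psi''(F)\int dx\,\varrho^2$.
\end{thm}

The sum rule thus acts as an entropy condition. We do not know whether, together with the
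equation, it gives uniqueness from $t=0$.

Linear equations for the law of a turbulent field go back to Hopf \cite{Hopf}. In the inviscid
limit they contain an anomalous term left over from the viscosity, and Polyakov \cite{Pol}
proposed to close the equation for forced Burgers turbulence by a short distance expansion.
Equation \eqref{eq:fwd} is an exact closure of this kind, with the distribution functional in
place of the characteristic functional. As we will see, $\Delta_kF$ has an expansion beginning
with $k^{1/2}$ and $k^{-1/2}$. The first term cancels the counterterm and the second is the
anomaly. Second order operators which only see infinite frequencies, and which obey the first
order chain rule, were introduced by L\'evy \cite{Levy}.

For the KPZ fixed point it was already known that the kernel in the Fredholm determinant evolves
linearly in its own arguments \cite{MQR,QR22}. What is new here is that this evolution can be
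produced by varying the profile, in a way which passes through the determinant. Quastel and
Rodriguez \cite{QRo} have recently characterized the one point distributions, for data bounded
above, by KP and their behaviour as $t\downarrow0$. The work closest to Theorem \ref{thm:gen} is
the preprint \cite{Gen}, which studies the generator of the stationary slope process $\p_x\fh$,
obtained as a limit of the KPZ equation. The stationary measure gives no mass to smooth profiles
or to any fixed initial condition. Our statements are pointwise and concern deterministic data,
and we do not use the results of \cite{Gen}.

The proof relies on the description of the kernel through Brownian motion hitting a curve
\cite{CQR,QR19,MQR}. We also use the technique of Moreno Flores, Quastel and Remenik
\cite{MFQR}, who differentiated the determinant under a local displacement of a parabolic
barrier and obtained a rank one kernel, the product of two normal derivatives. Formula
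\eqref{eq:DK} below is the version of this for a general smooth curve; it is a case of
Hadamard's variational formula. Reading off a Dirichlet-to-Neumann map from oscillating data is
a standard device in inverse problems \cite{SU}.

\section{Derivation of the equations}\label{sec:deriv}

We begin by recalling the formula for $F$. Let
\begin{equation}\label{eq:S}
 S_{t,x}(z)=\frac1{2\pi\I}\int_\Gamma d\zeta\,e^{t\zeta^3/3+x\zeta^2+z\zeta},
\end{equation}
where $\Gamma=\{1+\rho e^{\pm\I\pi/3}:\rho\ge0\}$ is oriented upwards. This is holomorphic in
$t\in\Sigma$ and satisfies $\p_xS=\p_z^2S$ and $\p_tS=\frac13\p_z^3S$. Given $y=(a,u)$ and
$y'=(b,v)$ in $\rr^2$, put
\[
 \varphi(x,r)=S_{t,x-a}(r-u),\qquad \varphi^*(x,r)=S_{t,b-x}(r-v).
\]
These solve the \emph{forward} and \emph{backward} heat equations $\varphi_x=\varphi_{rr}$ and
$\varphi^*_x=-\varphi^*_{rr}$. Let $B$ be a Brownian motion with generator $\p^2$ started at
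$r$, let $\tau_\pm=\inf\{s\ge0:B(s)\le h(x\pm s)\}$, and define
\begin{equation}\label{eq:w}
\begin{aligned}
 w(x,r)&=\ee\big[\varphi(x-\tau_-,B(\tau_-))\uno{\tau_-<\infty}\big],\\
 w^*(x,r)&=\ee\big[\varphi^*(x+\tau_+,B(\tau_+))\uno{\tau_+<\infty}\big],
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:K}
 K(y,y')=\int_{-\infty}^\infty dr\,\big(w\varphi^*+\varphi w^*-ww^*\big)(0,r).
\end{equation}
Suppose that $g$ is finite exactly on a finite set $A$. Let $Y=\{(a,u):a\in A,\ u>g(a)\}$ and
$N(y,y')=e^{(b-a)\p^2}(u,v)\uno{a<b}$. Then for $h\in\UC$ and $t>0$,
\begin{equation}\label{eq:MQR}
 F(t,h,g)=\det(I+N-K)_{L^2(Y)},
\end{equation}
the determinant being given by its Fredholm series; see \cite[Sections 3 and 4]{MQR} or
\cite[Section 1.1]{QR22}. We use three more facts from \cite{MQR}: the Markov property, the
continuity of $\fh(t,\cdot)$ for $t>0$, and skew time reversibility,
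\begin{equation}\label{eq:skew}
 F(t,h,g)=F(t,-g,-h).
\end{equation}

Now let $h\in\cH$ and $g$ be as in Theorem \ref{thm:main}(a). Write $p=h'$,
$\alpha=\|p\|_\infty+1$ and $\delta=\frac12\min\{\gamma,1\}$. We let $t$ range over a compact set
$T\subset\Sigma$, and fix $M\ge\max\{M_0,\alpha+3\}$, with $M_0$ as in Lemma \ref{lem:airy}. Set
\begin{equation}\label{eq:spaces}
 W(x)=\frac{e^{Mx}}{\cosh\delta x},\qquad \cX=W\,C_b^\infty(\rr),\qquad
 \cY=W(x)e^{-z}\,C_b^\infty(\rr\times[0,\infty)),
\end{equation}
with the seminorms inherited from $C_b^\infty$. In the coordinate $z=r-h(x)$, the forward heat
equation above the graph of $h$ reads
\begin{equation}\label{eq:flat}
 U_x=U_{zz}+pU_z,\qquad z>0.
\end{equation}
By Lemma \ref{lem:bvp}, every $f\in\cX$ is the boundary value of a unique solution $U\in\cY$,
which we call a \emph{decaying} solution. The \emph{Dirichlet-to-Neumann map}
$\Lambda f=-U_z(\cdot,0)$ is continuous on $\cX$. Reflecting $x\mapsto-x$ gives the corresponding
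objects $\cX^*$, $\cY^*$ and $\Lambda^*$ for the backward equation. (The star does not denote an
adjoint.) The product of an element of $\cX$ and one of $\cX^*$ decays exponentially, along with
all its derivatives.

Let $\eta$ be the function in Lemma \ref{lem:airy}, and put
\[
 \omega(y)=e^{-Ma+\delta|a|}\eta(u-h(a)),\qquad \omega^*(y')=e^{Mb+\delta|b|}\eta(v-h(b)).
\]
For $|z|\le1$ we have $h(x)+z-u\le\alpha|x-a|+1-(u-h(a))$, so that lemma gives
\begin{equation}\label{eq:phibd}
 |\p_r^j\varphi(x,h(x)+z)|\le C_j\,\omega(y)W(x),\qquad
 |\p_r^j\varphi^*(x,h(x)+z)|\le C_j\,\omega^*(y')W(-x).
\end{equation}
Derivatives in $x$ and $t$ reduce to derivatives in $r$. Hence the restriction to the graph of
$\varphi/\omega(y)$, or of any of its derivatives, stays in a bounded subset of $\cX$ as $y$ and
$t$ vary. By Lemma \ref{lem:bvp}, above the graph $w$ is the decaying solution with the same
boundary values as $\varphi$. The same holds for $\varphi^*$ and $w^*$. So $\psi=\varphi-w$ and
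$\psi^*=\varphi^*-w^*$ vanish on the graph. Everything will be expressed through their normal
derivatives
\[
 n(x)=\psi_r(x,h(x)),\qquad n^*(x)=\psi^*_r(x,h(x)).
\]
From now on, integrals in $x$ are over $\rr$ unless indicated, and functions of $(x,r)$ inside
them are evaluated at $r=h(x)$. We show in Lemma \ref{lem:kernel} that
\begin{equation}\label{eq:Kbdry}
 K(y,y')=\int dx\,\varphi\,n^*
\end{equation}
for $t>0$, and we take this as the definition of $K$ for complex $t$.

Let $\cB$ be the Banach space of Borel kernels with norm
$\|K\|=\sup|K(y,y')|/(\omega(y)\omega^*(y'))$. The expressions below are bilinear in
$(\varphi,\varphi^*)$, and each estimate involves finitely many seminorms of these functions.
By \eqref{eq:phibd}, all the derivatives and expansions of $K$ which we compute therefore hold
in $\cB$.

In Lemma \ref{lem:series} we extend \eqref{eq:MQR} to our general barrier. The result is that
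there is a signed measure $Q$, depending only on $g$, such that
\begin{equation}\label{eq:series}
 F(t,h,g)=\fD(K):=\sum_{m\ge0}\frac{(-1)^m}{m!}\int\prod_{i=1}^mQ(dy_i,dy_i')\,
 \det\big[K(y_i,y_j')\big]_{i,j=1}^m.
\end{equation}
The number $q=\int|Q|(dy,dy')\,\omega(y)\omega^*(y')$ is finite, with a bound which depends on
$g$ only through $\gamma$ and $C_0$. By Hadamard's inequality the $m$-th term is at most
$m^{m/2}(q\|K\|)^m/m!$. So $\fD$ is an entire function on $\cB$, and it and its derivatives are
bounded in terms of $q$ and $\|K\|$. All the dependence on $t$ and $h$ is now in $K$.

Our computations rest on Green's identity. For a forward solution $\theta$ and a backward
solution $\theta^*$, whose derivatives on the graph lie in $\cX$ and $\cX^*$, let
\[
 [\theta,\theta^*]=\int dx\,\big(\theta_r\theta^*-\theta\theta^*_r+p\,\theta\theta^*\big).
\]
If both are decaying, the integrand is $-\frac d{dx}\int_{h(x)}^\infty dr\,\theta\theta^*$, and
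this last integral vanishes as $x\to\pm\infty$. Therefore
\begin{equation}\label{eq:green}
 [\theta,\theta^*]=0\quad\text{for decaying solutions},
\end{equation}
or equivalently
\begin{equation}\label{eq:adj}
 \int dx\,f^*\Lambda f=\int dx\,f\,(\Lambda^*+p)f^*,\qquad f\in\cX,\ f^*\in\cX^*.
\end{equation}
Whether or not the solutions are decaying, we have
\begin{equation}\label{eq:parts}
 [\theta_r,\theta^*]+[\theta,\theta^*_r]=\int dx\,(\p_x+p\p_r)(\theta\theta^*)=0,
\end{equation}
because the integrand is a total derivative along the graph. We also record what the heat
equations say on the graph. Differentiating $\psi=0$, $\psi^*=0$ and $\psi_r=n$ along it gives
\begin{equation}\label{eq:jets}
 \psi_{rr}=-pn,\qquad \psi^*_{rr}=pn^*,\qquad \psi_{rrr}=n'+p^2n.
\end{equation}

First we compute the time derivative. Since $\psi^*=0$ and $w=\varphi$ on the graph,
\eqref{eq:Kbdry} and \eqref{eq:green} give $K=-[w,\psi^*]=-[w,\varphi^*]$. We use
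\eqref{eq:Kbdry} when $\p_t$ falls on $\varphi$, and this second expression when it falls on
$\varphi^*$, to get
\[
 3\,\p_tK=\int dx\,\varphi_{rrr}\,n^*-[w,\varphi^*_{rrr}].
\]
Applying \eqref{eq:parts} three times, and then \eqref{eq:green} to $w_{rrr}$ and $w^*$,
\[
 -[w,\varphi^*_{rrr}]=[w_{rrr},\varphi^*]=[w_{rrr},\psi^*]=-\int dx\,w_{rrr}\,n^*.
\]
With \eqref{eq:jets} we conclude that
\begin{equation}\label{eq:dtK}
 \p_tK=\frac13\int dx\,\psi_{rrr}\,n^*=\frac13\int dx\,(n'+p^2n)\,n^*.
\end{equation}

Next we replace $h$ by $h+\ep\xi$, and denote $\p_\ep|_{\ep=0}$ by a dot. In the coordinate
$z=r-h-\ep\xi$, the function $w$ becomes the solution $U$ of \eqref{eq:flat} with coefficient
$p+\ep\xi'$ and boundary values $\varphi(x,h+\ep\xi)$. By \eqref{eq:phibd} and Lemma
\ref{lem:bvp}, $U$ is a smooth function of $(t,\ep)$ with values in $\cY$ for small $\ep$,
holomorphic in $t$. It follows that $K$ has the same properties with values in $\cB$.
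Differentiating the equation,
\[
 \dot U_x=\dot U_{zz}+p\dot U_z+\xi'U_z,\qquad \dot U(\cdot,0)=\xi\varphi_r.
\]
The function $\xi U_z$ solves the same inhomogeneous equation. So $\dot U-\xi U_z$ is the
decaying solution with boundary values $\xi(\varphi_r-w_r)=\xi n$. Since
$n=\varphi_r-U_z$ on the graph, we get $\dot n=\Lambda(\xi n)+\xi\psi_{rr}$. The same argument
applies to $n^*$, and \eqref{eq:jets} gives
\begin{equation}\label{eq:ndot}
 \dot n=(\Lambda-p)(\xi n),\qquad \dot n^*=(\Lambda^*+p)(\xi n^*).
\end{equation}
Now differentiate \eqref{eq:Kbdry}, and use \eqref{eq:adj} and $n=\varphi_r+\Lambda\varphi$:
\begin{equation}\label{eq:DK}
 DK[\xi]=\int dx\,\big(\xi\varphi_rn^*+\varphi\,(\Lambda^*+p)(\xi n^*)\big)=\int dx\,\xi\,nn^*.
\end{equation}
This holds at each of the profiles $h+\ep\xi$, so we may differentiate once more. The two terms
containing $p$ in \eqref{eq:ndot} cancel, leaving
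\begin{equation}\label{eq:D2K}
 D^2K[\xi]=\int dx\,\xi\,\big(n^*\Lambda(\xi n)+n\,\Lambda^*(\xi n^*)\big).
\end{equation}

We take $\xi=\cos(k\,\cdot)$ and $\xi=\sin(k\,\cdot)$ in \eqref{eq:D2K} and add. The result is
\begin{equation}\label{eq:beta}
 \Delta_kK=\tfrac12\big(\beta(k)+\beta(-k)+\beta^*(k)+\beta^*(-k)\big),
\end{equation}
where
\[
 \beta(k)=\int dx\,n^*e^{-\I kx}\Lambda(e^{\I k\cdot}n),\qquad
 \beta^*(k)=\int dx\,n\,e^{\I kx}\Lambda^*(e^{-\I k\cdot}n^*).
\]
Let $\sigma=(\I k)^{1/2}$, with the principal branch. Lemma \ref{lem:wkb} shows that, as
$|k|\to\infty$,
\begin{equation}\label{eq:betaexp}
 \beta(k)=\beta_1\sigma+\beta_0+\beta_{-1}\sigma^{-1}+\beta_{-2}\sigma^{-2}+O(|k|^{-3/2}),
\end{equation}
where, in view of \eqref{eq:DK},
\begin{equation}\label{eq:coef}
\begin{aligned}
 \beta_1&=DK[1], & \beta_0&=\tfrac12DK[p],\\
 \beta_{-1}&=\tfrac12\int dx\,n'n^*+\tfrac18DK[p^2],\qquad & \beta_{-2}&=-\tfrac18DK[p'].
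\end{aligned}
\end{equation}
The reflection $x\mapsto-x$ exchanges $n$ with $n^*$ and $\beta$ with $\beta^*$, and it changes
the signs of $p$ and of $d/dx$. Since $-\int dx\,n\,(n^*)'=\int dx\,n'n^*$, the function
$\beta^*$ has the same expansion as $\beta$, except that $\beta_0$ is replaced by $-\beta_0$.
For $k>0$ the even parts of $\sigma$, $\sigma^{-1}$ and $\sigma^{-2}$ are $\sqrt{k/2}$,
$1/\sqrt{2k}$ and $0$. Hence
\begin{equation}\label{eq:DeltaK}
 \Delta_kK=\sqrt{2k}\,DK[1]+\frac{2\beta_{-1}}{\sqrt{2k}}+O(k^{-3/2}).
\end{equation}
We insert this in \eqref{eq:L}. The terms of order $k$ cancel, and comparing with
\eqref{eq:dtK} we find
\begin{equation}\label{eq:LK}
 \cL_kK=\Big(\frac14+\frac1{12}\Big)\int dx\,p^2nn^*+\frac13\int dx\,n'n^*+O(1/k)
 =\p_tK+O(1/k).
\end{equation}

It remains to pass to the determinant. By \eqref{eq:series} and the chain rule,
\begin{equation}\label{eq:chain}
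 \cL_kF=\fD'(K)[\cL_kK]+\tfrac13\sqrt{2k}\,R_k,\qquad
 R_k=\sum_{\xi\in\{\cos(k\cdot),\,\sin(k\cdot)\}}\fD''(K)\big[DK[\xi],DK[\xi]\big].
\end{equation}
Integrating by parts in \eqref{eq:DK} shows that $\|DK[\xi]\|\le C/(1+k)$ for these two
directions. So $|R_k|\le C/(1+k)^2$, and \eqref{eq:LK} gives
\begin{equation}\label{eq:final}
 \cL_kF=\fD'(K)[\p_tK]+O(1/k)=\p_tF+O(1/k).
\end{equation}
The estimate is locally uniform in $t\in\Sigma$, and depends on $g$ only through $q$. This proves
Theorem \ref{thm:main}(a). Part (b) follows from \eqref{eq:skew}, since replacing the profile by
its negative changes the sign of $D$ and preserves $\Delta_k$.

We turn to Theorem \ref{thm:gen}. For $h\in\UC$ and large $j$, the functions
$\sup_{x'}\{h(x')-j|x-x'|\}$ are finite and Lipschitz, and they decrease to $h$. Mollify the
$j$-th one with uniform error at most $2^{-j}$ and add $2^{2-j}$. This produces a sequence in
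$\cH$ which decreases to $h$. (Applied to $-g$, for a barrier $g$ which is finite on a finite set,
the same construction gives smooth barriers of growing slope which increase to $g$. This is why
the barriers in Theorem \ref{thm:main}(b) determine the finite dimensional distributions.)

By linearity we may take $\Phi=F(s,\cdot,g)$ with $g$ finite on a finite set. The Markov property
gives $P_t\Phi=F(s+t,\cdot,g)$. By Lemma \ref{lem:rough} and \eqref{eq:bwd}, for any sequence
$h_j\in\cH$ decreasing to $h$,
\[
 \lim_{t\downarrow0}\frac{P_t\Phi(h)-\Phi(h)}t=\p_sF(s,h,g)
 =\lim_{j\to\infty}\p_sF(s,h_j,g)=\lim_{j\to\infty}\cL\Phi(h_j).
\]
If $h\in\cH$ we can take $h_j=h$. This completes the proof.

\section{Uniqueness and the sum rule}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Condition \eqref{eq:sep} holds, with some $C_0$, for every profile in $h+C_b^\infty$. So Section
\ref{sec:deriv} shows that $\fD(K)$ is an analytic solution on $\Sigma\times(h+C_b^\infty)$
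which extends $F$.

Let $G$ be any analytic solution. By Cauchy's formula, $\p_t$ commutes with $\cL_k$ and with
locally uniform limits, so $\p_tG$ is again an analytic solution. By induction,
$\p_t^jG=\cL^jG$ for all $j$. The right side at time $s$ is computed from $G(s,\cdot)$ alone.
Thus $G(s,\cdot)$ determines the Taylor series at $s$, and hence $G$ on the connected set
$\Omega$. For $G=F$ this series is \eqref{eq:exp}. It converges for $|t|\le s/3$ because
$\sin(\pi/8)>1/3$.
\end{proof}

The sum rule has two sources: the heat equation is causal, and the first variation
\eqref{eq:DK} is a superposition of kernels of rank one.

\begin{proof}[Proof of Theorem \ref{thm:sum}]
We first prove \eqref{eq:sum} with $K$ in place of $F$. The function $\beta$ is continuous on
$\rr$, so by \eqref{eq:betaexp}
\[
 \vartheta(k)=\beta(k)-\beta_1\sigma-\beta_0-\beta_{-1}\sigma^{-1}-\frac{\beta_{-2}}{1+\I k}
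\]
is integrable. We claim that its integral vanishes. Let $\chi$ be smooth with compact support in
$(-\infty,0)$, and write $\chi(s)=\int dk\,\hat\chi(k)e^{-\I ks}$. The seminorms of
$e^{\I k\cdot}n$ in $\cX$ grow polynomially in $k$, so the continuity of $\Lambda$ gives
\[
 \int dk\,\hat\chi(k)\beta(k)=\int dx\,n^*(x)\,\Lambda\big(\chi(x-\cdot)\,n\big)(x).
\]
For fixed $x$, the function $\chi(x-\cdot)n$ vanishes on $(-\infty,x]$. By \eqref{eq:rep} so does
the corresponding decaying solution, and the right side is zero.

The four terms subtracted from $\beta$ are holomorphic in $\Im k<0$, with polynomial growth and
an integrable singularity at $0$. In that half-plane $\hat\chi$ is holomorphic and rapidly
decreasing. So these terms also integrate to zero against $\hat\chi$. It follows that the
continuous function $s\mapsto\int dk\,\vartheta(k)e^{\I ks}$ vanishes for $s<0$, and therefore at
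$s=0$. This is the claim.

The same holds for $\beta^*$. Adding the two identities, and using \eqref{eq:beta} and
\eqref{eq:coef}, we obtain
\[
 \int_0^\infty dk\,\Big(\Delta_kK-\sqrt{2k}\,DK[1]-\frac{2\beta_{-1}}{\sqrt{2k}}\Big)
 =\int_0^\infty dk\,\frac{2\beta_{-2}}{1+k^2}=-\frac\pi8\,DK[h''].
\]
The integrand on the left is $3(\cL_kK-\cL K)/\sqrt{2k}$, so this is \eqref{eq:sum} for $K$. By
\eqref{eq:DeltaK} the integral converges absolutely in $\cB$, and we may apply $\fD'(K)$.

In view of \eqref{eq:chain}, what is left is to show that $\int_0^\infty dk\,R_k=0$. For a kernel
$\Theta$, expanding the determinants in \eqref{eq:series} expresses $\fD''(K)[\Theta,\Theta]$ as
an absolutely convergent integral of the minors
\[
 \Theta(y_1,y_1')\Theta(y_2,y_2')-\Theta(y_1,y_2')\Theta(y_2,y_1'),
\]
against a measure which does not depend on $\Theta$. Note that $n=n_y$ depends only on $y$, and
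$n^*=n^*_{y'}$ only on $y'$. By \eqref{eq:DK} and Parseval's identity,
\[
 \int_0^\infty dk\sum_{\xi\in\{\cos(k\cdot),\,\sin(k\cdot)\}}
 DK[\xi](y_1,y_1')\,DK[\xi](y_2,y_2')=\pi\int dx\,n_{y_1}n_{y_2}n^*_{y_1'}n^*_{y_2'}.
\]
This is symmetric in $y_1'$ and $y_2'$, so each minor integrates to zero. The bound
$\|DK[\xi]\|\le C/(1+k)$ justifies the use of Fubini's theorem, and \eqref{eq:sum} follows.

Finally, \eqref{eq:DK} gives $DF[\xi]=\int dx\,\xi\varrho$, where $\varrho(x)$ is $\fD'(K)$
applied to the kernel $n_y(x)n^*_{y'}(x)$. This function decays exponentially with all its
derivatives. The chain rule gives
\[
 \cL_k\Psi(F)=\Psi'(F)\,\cL_kF+\tfrac13\sqrt{2k}\,\Psi''(F)
 \Big|\int dx\,e^{\I kx}\varrho(x)\Big|^2.
\]
Letting $k\to\infty$ we see that $\Psi(F)$ solves \eqref{eq:bwd}. The last assertion follows from
\eqref{eq:sum} and Parseval's identity.
\end{proof}

\appendix

\section{Technical estimates}

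Here we prove the lemmas used in Section \ref{sec:deriv}, keeping its notation. The positive
constants $c$ and $C$ may change from line to line, and $s_-=\max\{-s,0\}$.

\begin{lem}\label{lem:airy}
Let $T\subset\Sigma$ be compact and $\alpha>0$. There are $c_0,M_0>0$ such that, with
$\eta(s)=\exp(-s+c_0s_-^{3/2})$, the following holds. For all $M\ge M_0$ and $j\ge0$ there is a
$C$ such that
\begin{equation}\label{eq:airy1}
 |\p_z^jS_{t,x}(z)|\le Ce^{Mx-|x|}\eta(s)\quad\text{for }t\in T,\ x,s\in\rr,\ z\le\alpha|x|+1-s.
\end{equation}
Also, for $\lambda\ge1$ and locally uniformly in real $t>0$,
\begin{equation}\label{eq:airy2}
 |\p_z^jS_{t,x}(z)|\le Ce^{\lambda z+\lambda^2x}\quad\text{for }z\in\rr,\ x\ge-t(\lambda-1).
\end{equation}
\end{lem}

\begin{proof}
On $\Gamma$ we have $\Re\zeta=1+\rho/2$, $\Re\zeta^2=1+\rho-\rho^2/2$ and
$\Re(t\zeta^3)\le C-c\rho^3$. Whenever $\Re\zeta\ge1$, the condition on $z$ gives
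\[
 \Re(z\zeta)\le(\alpha|x|+1+s_-)\Re\zeta-s.
\]
Suppose $x\ge0$. Since $\Re\zeta^2+\alpha\Re\zeta$ is bounded above on $\Gamma$, Young's
inequality bounds the real part of the exponent in \eqref{eq:S} by
$C(1+x)-c\rho^3-s+c_0s_-^{3/2}$.

Suppose $x<0$. We shift the contour to $\zeta=|x|/t+\zeta'$, $\zeta'\in\Gamma$, and the exponent
becomes
\[
 \frac{t(\zeta')^3}3-\frac{2|x|^3}{3t^2}-\frac{x^2\zeta'}t+z\zeta.
\]
Here $\Re t^{-2}\ge c$, and $\Re(\zeta'/t)\ge0$ because $\pi/3+\pi/8<\pi/2$. Moreover
$1\le\Re\zeta\le C(1+|x|+\rho)$. So the real part is at most
$C-c(|x|^3+\rho^3)-s+c_0s_-^{3/2}$. Derivatives in $z$ only insert a factor $\zeta^j$, and
\eqref{eq:airy1} follows in both cases.

For \eqref{eq:airy2}, move the contour to $\Re\zeta=\lambda$. There the exponential has modulus
$\exp\big(t\lambda^3/3+\lambda^2x+\lambda z-(t\lambda+x)(\Im\zeta)^2\big)$, and $t\lambda+x\ge t$.
\end{proof}

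We will use that $\eta(s+s')\le e^{-s'}\eta(s)$ for $s'\ge0$. In particular $\eta$ is decreasing
and $\int_s^\infty\eta\le\eta(s)$.

In the next lemma we allow faster decay in $z$. Let $\cY_\kappa$ be defined as $\cY$ in
\eqref{eq:spaces}, with $e^{-\kappa z}$ in place of $e^{-z}$.

\begin{lem}\label{lem:bvp}
Let $\kappa\ge1$, $M\ge\kappa^2+\kappa\alpha+2$, and let $p\in C_b^\infty$ be real with
$\|p\|_\infty\le\alpha$. For $f\in\cX$ and $Z\in\cY_\kappa$ there is a unique $U\in\cY_\kappa$
such that
\[
 U_x=U_{zz}+pU_z+Z,\qquad U(\cdot,0)=f.
\]
Each seminorm of $U$ is bounded in terms of finitely many seminorms of $f$ and $Z$, uniformly for
$p$ in bounded subsets of $C_b^\infty$. If $p=p_0+\ep\xi'$, and $f$ and $Z$ depend smoothly on
$\ep$ and other parameters, then so does $U$. If $Z=0$ and $p=h'$, then
\begin{equation}\label{eq:rep}
 U(x,r-h(x))=\ee\big[f(x-\tau_-)\uno{\tau_-<\infty}\big],\qquad r\ge h(x).
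\end{equation}
\end{lem}

\begin{proof}
The function $V=e^{\kappa z}U/W$ has to solve
\[
 V_x=V_{zz}+(p-2\kappa)V_z-\nu V+e^{\kappa z}Z/W,\qquad \nu=W'/W-\kappa^2+\kappa p\ge1.
\]
The coefficients and the data are in $C_b^\infty$. Since $\nu\ge1$, the maximum principle bounds
any bounded solution by $\|f/W\|_\infty+\|e^{\kappa z}Z/W\|_\infty$, which gives uniqueness. The
interior and boundary Schauder estimates on unit boxes \cite[Chapter IV]{LSU} then bound all
derivatives of $V$, with the stated uniformity. For existence, multiply the data by a smooth
cutoff which vanishes for $x\le-L$ and equals one for $x\ge-L+1$. Solve the initial-boundary
value problem from zero initial data, and let $L\to\infty$ using these bounds.

The difference $U_\ep-U_{\ep'}$ of two solutions solves the problem with coefficient
$p_0+\ep\xi'$, boundary values $f_\ep-f_{\ep'}$ and source
$Z_\ep-Z_{\ep'}+(\ep-\ep')\xi'\p_zU_{\ep'}$. The bounds show first that $U$ is Lipschitz in
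$\ep$. They then show that the difference quotients converge to the solution of the
differentiated problem. That problem has the same form, so we can iterate. Other parameters are
handled by linearity.

Finally, if $Z=0$, the left side of \eqref{eq:rep} solves the heat equation above the graph and
is bounded by $CW(x)$. Evaluated at $(x-s,B(s))$ and stopped at $\tau_-$, it is a bounded
martingale. It tends to zero on $\{\tau_-=\infty\}$ since $W(-\infty)=0$, and \eqref{eq:rep}
follows.
\end{proof}

\begin{lem}\label{lem:wkb}
As $|k|\to\infty$, uniformly in $x$ and for $f$ in bounded subsets of $\cX$,
\[
 e^{-\I kx}\Lambda(e^{\I k\cdot}f)=\sigma f+\frac{pf}2
 +\frac1\sigma\Big(\frac{f'}2+\frac{p^2f}8\Big)-\frac{p'f}{8\sigma^2}+O\big(|k|^{-3/2}W(x)\big).
\]
\end{lem}

\begin{proof}
We look for an approximate solution $U=e^{\I kx-\sigma z-pz/2}P(x,z)$ of \eqref{eq:flat}. Since
$\sigma^2=\I k$,
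\[
 U_x-U_{zz}-pU_z=e^{\I kx-\sigma z-pz/2}\big(2\sigma P_z-\mathcal TP\big),\qquad
 \mathcal TP=P_{zz}-P_x-\tfrac14p^2P+\tfrac12p'zP.
\]
Take $P=\sum_{j=0}^J\sigma^{-j}P_j$, with $P_0=f$ and $P_{j+1}=\frac12\int_0^z\mathcal TP_j$. Each
$P_j$ is a polynomial in $z$ with coefficients in $\cX$. We have $U(x,0)=e^{\I kx}f(x)$ and
$2\sigma P_z-\mathcal TP=-\sigma^{-J}\mathcal TP_J$.

For large $|k|$ we have $\Re\sigma\ge\alpha+2$. Then $U\in\cY$, and the seminorms of order $m$ of
the residual in $\cY$ are $O(|k|^{m-J/2})$. Apply Lemma \ref{lem:bvp} to the difference between
$U$ and the exact solution. It shows that their normal derivatives differ by
$O(|k|^{m-J/2}W)$, for some $m$ which does not depend on $J$. We choose $J=2m+3$. It remains to
compute
\[
 -e^{-\I kx}U_z(x,0)=(\sigma+p/2)f-\sum_{j=1}^J\sigma^{-j}\p_zP_j(x,0).
\]
The recursion gives $P_1=-\frac12z(f'+\frac14p^2f)+\frac18z^2p'f$ and
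$\p_zP_2(x,0)=\frac18p'f$, which is the statement.
\end{proof}

\begin{lem}\label{lem:kernel}
For $h\in\cH$ and $t>0$, the kernel \eqref{eq:K} satisfies
$K=\int dx\,\varphi\,n^*=\int dx\,n\,\varphi^*$.
\end{lem}

\begin{proof}
Fix $y$ and $y'$. Below the graph $w^*=\varphi^*$, so $K=J_+(0)+J_-(0)$ with
\[
 J_+(x)=\int_{-\infty}^{h(x)}dr\,\varphi\varphi^*+\int_{h(x)}^\infty dr\,\varphi w^*,\qquad
 J_-(x)=\int_{h(x)}^\infty dr\,w\psi^*.
\]
We consider $J_+$ for $x\ge0$ and $J_-$ for $x\le0$. Let $\lambda=1+(|a|+|b|)/t$ and
$\kappa=\lambda+1$. The functions \eqref{eq:w} do not depend on $M$ or $\kappa$, so for this
proof we may apply \eqref{eq:phibd} and Lemma \ref{lem:bvp} with this $\kappa$ and with $M$ as
large as we like.

For $x\ge0$, \eqref{eq:airy2} gives $\varphi=O(e^{\lambda r+\lambda^2x})$. Above the graph
$w^*=O(e^{-Mx-\kappa(r-h(x))})$, and below it $\varphi^*=O(e^{-Mx-(h(x)-r)})$ by
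\eqref{eq:airy1}. The same bounds hold for derivatives. Hence $J_+$ can be differentiated under
the integral, and $J_+(x)\to0$ as $x\to\infty$. The reflected bounds control $w\varphi^*$ for
$x\le0$, while $ww^*=O(e^{-2\delta|x|-2\kappa(r-h(x))})$. So the same statements hold for $J_-$,
as $x\to-\infty$.

For a forward and a backward solution,
$\p_x(\theta\theta^*)=\p_r(\theta_r\theta^*-\theta\theta^*_r)$. Since $w=\varphi$ and
$w^*=\varphi^*$ on the graph, this gives $J_+'=-\varphi n^*$ and $J_-'=\varphi n^*$. Integrating
proves the first formula, and the second is its reflection.
\end{proof}

\begin{lem}\label{lem:series}
For $-g\in\UC$ there is a signed measure $Q$ such that \eqref{eq:series} holds for all $t>0$ and
all $h\in\cH$ satisfying \eqref{eq:sep}. The number $q$ has a finite bound which depends on $g$
only through $\gamma$ and $C_0$.
\end{lem}

\begin{proof}
For integers $i$ let $I_i=[i,i+1)$, and let $E_i$ be the event that $B(x)>g(x)$ for some
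$x\in I_i$. Put
\[
 \chi_{ii}=\uno{E_i},\qquad
 \chi_{ij}=-\uno{E_i}\uno{E_j}\prod_{i<l<j}(1-\uno{E_l})\quad\text{for }i<j.
\]
We define $Q=\sum_{i\le j}Q_{ij}$, where $Q_{ij}$ is carried by the pairs $y=(j+1,u)$,
$y'=(i,v)$, and is given there by
\[
 Q_{ij}(du,dv)=dv\;\ee_{B(i)=v}\big[\chi_{ij}\uno{B(j+1)\in du}\big].
\]

Let $O_i$ be the oscillation of $B$ on $[i,i+1]$, which depends only on the increments of $B$. By
\eqref{eq:sep}, on $E_i\cap E_j$ we have
\[
 v-h(i)\ge\gamma|i|-C-O_i,\qquad u-h(j+1)\ge\gamma|j|-C-O_j.
\]
We bound $\eta(u-h(j+1))$ by monotonicity and then integrate $\eta(v-h(i))$ over $v$. Since
$e^{-M(j+1-i)}\le1$,
\begin{equation}\label{eq:Qbd}
 \int dv\,\ee_{B(i)=v}\big[\uno{E_i\cap E_j}\,\omega(y)\omega^*(y')\big]
 \le Ce^{-(\gamma-\delta)(|i|+|j|)}\,\ee\big[\eta(-C-O_0)^2\big].
\end{equation}
The expectation is finite because $O_0$ has Gaussian tails. Summing over $i\le j$ bounds $q$.

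To prove \eqref{eq:series}, assume first that $g$ is finite exactly on a finite set $A$. Choose
numbers $\ep_a\in(0,\frac12)$, strictly decreasing in $a\in A$, and multiply the kernels in
\eqref{eq:MQR} by $e^{-\ep_au+\ep_bv}$. This does not change the Fredholm series. Afterwards $N$
and $K$ are both bounded by $Ce^{-c(u+v)}$ on $Y$, so Fredholm's product formula applies. Since
$N$ is strictly triangular, $\det(I+N)=1$, and
\[
 F=\det\big(I-(I+N)^{-1}K\big).
\]
This is a series of the form \eqref{eq:series}, with $Q$ replaced by the measure
$dy'\,(I+N)^{-1}(y',dy)$. Expanding $(I+N)^{-1}=\sum_m(-N)^m$ writes this measure as the sum,
over nonempty $A'\subset A$, of
\[
 (-1)^{|A'|-1}\,dv\;\pp_{B(b)=v}\big(B>g\text{ on }A',\ B(a)\in du\big),\qquad
 b=\min A',\quad a=\max A'.
\]

Now $e^{s\p^2}S_{t,x}=S_{t,x+s}$ for $s>0$. By the two formulas of Lemma \ref{lem:kernel} and
Fubini's theorem, it follows that
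\[
 K((a,\cdot),y')=e^{s\p^2}K((a+s,\cdot),y'),\qquad K(y,(b,\cdot))=e^{s\p^2}K(y,(b-s,\cdot)).
\]
The determinant in \eqref{eq:series} is linear in each row and in each column. So the series does
not change if, in the term indexed by $A'$, we start the Brownian motion at time
$i=\lfloor b\rfloor$ and run it up to time $j+1=\lfloor a\rfloor+1$. For fixed $i$ and $j$,
inclusion-exclusion shows that the sum of $(-1)^{|A'|-1}\uno{B>g\text{ on }A'}$ over the
corresponding sets $A'$ is $\chi_{ij}$. This proves \eqref{eq:series} for such $g$.

For general $g$, choose a countable set $A\subset\{g<\infty\}$ such that, for each $i$, the graph
of $g$ over $A\cap I_i$ is dense in its graph over $\{g<\infty\}\cap I_i$. A continuous function
exceeds $g$ somewhere in $I_i$ if and only if it does so in $A\cap I_i$. Take finite sets
$A_l\uparrow A$, and let $g_l$ equal $g$ on $A_l$ and $+\infty$ elsewhere. Since $\fh(t,\cdot)$ is
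continuous, $F(t,h,g_l)\to F(t,h,g)$. Since $B$ is continuous, the events $E_i$ for $g_l$
increase to those for $g$. By \eqref{eq:Qbd} and dominated convergence, the measures converge in
total variation with weight $\omega\omega^*$. Hadamard's inequality then allows us to pass to the
limit in the series.
\end{proof}

\begin{lem}\label{lem:rough}
Let $g$ be finite exactly on a finite set, and let $h_j\in\cH$ decrease to $h\in\UC$. Then
$F(t,h,g)$ is differentiable in $t>0$, and $\p_tF(t,h_j,g)\to\p_tF(t,h,g)$.
\end{lem}

\begin{proof}
Choose $\alpha$ so that $h_1(x)\le\alpha(1+|x|)$. The following bounds are uniform over all
profiles below this function, over $y,y'\in Y$, and over $t$ in a compact subinterval of
$(0,\infty)$. Note that $a$ and $b$ take finitely many values, and that $u$ and $v$ are bounded
below. Let $m\le3$.

By \eqref{eq:airy2} there is a $\lambda\ge1$ such that
$|\p_t^m\varphi(0,r)|\le Ce^{-u}e^{\lambda r}$. Put $\kappa=\lambda+1$. In the region $x\ge0$,
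$r\le\alpha(1+x)$, apply \eqref{eq:airy1} with $s=\alpha|b-x|+1-r+v$, which is bounded below
there. For $M\ge\max\{M_0,\kappa^2+(1+\kappa)\alpha\}$ this gives
\[
 |\p_t^m\varphi^*(x,r)|\le Ce^{-v}e^{r-Mx}\le Ce^{-v}\min\big\{e^{r-x},e^{-\kappa r-\kappa^2x}\big\}.
\]
Both functions in the minimum are positive martingales along $(x,B(x))$. So by optional stopping,
$|\p_t^mw^*(0,r)|\le Ce^{-v}\min\{e^r,e^{-\kappa r}\}$. The same bounds hold with the starred and
unstarred functions exchanged. The integrand in \eqref{eq:K} and its time derivatives are
therefore bounded by $Ce^{-u-v-|r|}$. After the conjugation used in the previous proof,
Hadamard's inequality shows that \eqref{eq:MQR} is twice continuously differentiable in $t$, with
uniformly bounded second derivative.

The hypographs of the $h_j$ are closed and decrease to the hypograph of $h$. Since $B$ is
continuous, the hitting times $\tau_\pm$ for $h_j$ increase to those for $h$. Where the limiting
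time is infinite, the integrands in \eqref{eq:w} tend to zero by the bound above. Dominated
convergence in \eqref{eq:w}, \eqref{eq:K} and the Fredholm series gives
$F(t,h_j,g)\to F(t,h,g)$. Pointwise convergence, together with a uniform bound on the second
derivatives, implies convergence of the first derivatives.
\end{proof}

\end{document}
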